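\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\F{\mathbb{F}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\PP{\mathbb{P}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Homotheties for Elliptic Curves over Number Fields of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$. We prove that the scalar matrices in the $p$-adic Galois image of $E$ have index in $\Z_p^\times$ bounded in terms of $d$ alone. When $d$ is odd, the adelic image contains the $c$th power of every scalar, with $c$ depending only on $d$. We also prove a conjecture of Lozano-Robledo on ramification in the field generated by a torsion point of a non-CM elliptic curve.
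\end{abstract}

\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over a number field $K$, and let $\rho_E:\Gal_K\to\GL_2(\widehat\Z)$ be the representation on its torsion points. We call a scalar matrix a \textbf{homothety}. A homothety in $\im\rho_E$ sends every torsion point to a known multiple of itself, so such elements give lower bounds for the degrees of torsion points. Lang conjectured that for any abelian variety the homotheties in the Galois image form an open subgroup of $\widehat\Z^\times$. Bogomolov \cite{Bog} proved the $p$-adic analogue, and Serre \cite{Serre86} showed that the image contains $(\widehat\Z^\times)^c$ for some $c$ depending on the variety. For an individual elliptic curve Lang's conjecture is known, and the question is how $c$ depends on $E$ and $K$. Over a fixed field there is the following result; see also Eckstein \cite{Eck}, and Lombardo and Tronto \cite{LT} for explicit $p$-adic bounds over $\Q$.

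\begin{thm}[David \cite{David}]
Let $K$ be a number field. There is a constant $C(K)$, depending on the degree, class number and discriminant of $K$, such that for every elliptic curve $E/K$ and every prime $p>C(K)$, the homotheties in the mod $p$ image have index at most $12$ in $\F_p^\times$.
\end{thm}

One would like a bound in which only the degree of $K$ appears. Such a bound contains Merel's uniform boundedness theorem \cite{Merel}. It would follow from Serre's Uniformity Conjecture for fields of degree $d$, but that conjecture is open even for $d=1$. We prove the bound unconditionally. Write $q_K$ for the largest prime $q$ such that $K$ contains $\sqrt q$ or $\sqrt{-q}$, with $q_K=1$ if there is none.

\begin{thm}\label{Main}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$.
\begin{enumerate}
\item There is a positive integer $c$, depending only on $d$, such that the $p$-adic Galois image of $E$ contains $(\Z_p^\times)^c$ for every prime $p$.
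\item There is a positive integer $c'$, depending only on $d$ and $q_K$, such that $\im\rho_E$ contains $(\widehat\Z^\times)^{c'}$. In particular, if $d$ is odd then $c'$ depends only on $d$.
\end{enumerate}
\end{thm}

Our methods also give the next statement, which was conjectured by Lozano-Robledo \cite{LR} and proved by him over $\Q$ and in other cases. Torsion over unramified extensions was bounded by Banwait and Derickx \cite{BD}.

\begin{thm}\label{Ram}
There is a constant $C(d)$ with the following property. Let $E$ be a non-CM elliptic curve over a number field $K$ of degree $d$, and let $P\in E(\overline K)$ have order $p^k$. Then some prime of $K(P)$ above $p$ has ramification index at least $\varphi(p^k)/C(d)$ over $\Q$.
\end{thm}

The first obstacle to Theorem \ref{Main} comes from rational isogenies. For example, if the cube of the character of a $p$-isogeny agrees with the cyclotomic character on inertia, then inertia supplies no nontrivial homotheties modulo $p$. The method of Mazur \cite{Mazur} and Momose \cite{Momose} bounds such $p$ in terms of $K$. Banwait and Derickx \cite{BD} obtain bounds in terms of the degree under a condition on the signature of the isogeny. For an arbitrary signature the difficult case is that of a non-integral $j$-invariant, and there we use the following theorem.

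\begin{thm}\label{AL}
For each $n$ there is a constant $p_1(n)$ with the following property. Let $p>p_1(n)$ be prime, and let $P\in X_0(p)(\overline\Q)$ be a non-cuspidal, non-CM point of degree at most $n$. If $j(P)$ has logarithmic Weil height at least $p^{9/10}$, then $P$ is Galois conjugate to its image under the Atkin--Lehner involution.
\end{thm}

The proof combines an explicit form of Mumford's gap principle \cite{Mumford} with the theorem of Kolyvagin and Logachev \cite{KL}. The closest earlier work is that of Parent \cite{Parent}, who used these two tools to bound the heights of quadratic points on $X_0(p)$. The use of the series for $L(f,1)$ to study the winding quotient goes back to VanderKam \cite{VdK}.

The second obstacle is that $p$ may ramify in $K$, and we must still produce the scalar $1+p$ exactly. At supersingular places we do this with higher ramification groups and a theorem of Fontaine \cite{Fontaine}; see Proposition \ref{local}. To pass to the adelic image we combine Goursat's Lemma with information about ramification, as in \cite{Serre72}, \cite[\S6]{BELOV} and \cite[\S4.2]{BGRW}.

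\begin{rmk}
We have not been able to remove the dependence on $q_K$ from Theorem \ref{Main}(ii). It serves only to exclude large primes $q$ for which the mod $q$ image consists of scalar multiples of unipotent matrices. The constants in Theorems \ref{Main} and \ref{Ram} are ineffective, because the small primes are handled by Theorem \ref{CT}.
\end{rmk}

\section{Background and Notation}

\subsection{Galois representations}
We write $\rho_{E,p^\infty}$ for the $p$-adic component of $\rho_E$. Its determinant is the cyclotomic character $\chi$, and a bar denotes reduction modulo $p$. The next result rests on the finiteness of points of low degree on curves of large gonality.

\begin{thm}[Cadoret, Tamagawa {\cite[Thm. 1.1]{CT}}; see {\cite[Thm. 2.3]{CP}}]\label{CT}
For each prime $p$ and each $n$ there is an $s$ such that $\im\rho_{E,p^\infty}$ contains $1+p^sM_2(\Z_p)$ for all non-CM elliptic curves $E$ over number fields of degree at most $n$.
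\end{thm}

\subsection{Subgroups of $\GL_2(\Z_p)$}
We use Dickson's classification of the subgroups of $\GL_2(\F_p)$ as it appears in \cite[\S2]{Serre72}.

\begin{lem}\label{Lie}
Let $p\ge5$, and let $Q$ be a closed pro-$p$ subgroup of $\GL_2(\Z_p)$. Then $\log$ maps $Q$ bijectively onto a $\Z_p$-Lie subalgebra of $M_2(\Z_p)$, with inverse $\exp$.
\end{lem}
\begin{proof}
For $g\in Q$ we have $(g-1)^2\equiv0\pmod p$, so the two series converge. The group $Q$ is torsion-free of dimension at most $4<p$, so it is saturable by \cite[Thm. A]{GSK}. By Lazard \cite{Lazard}, $Q$ is therefore closed under the limit formulas expressing the sum and the bracket of two logarithms.
\end{proof}

If an automorphism $t$ of order prime to $p$ acts on a pro-$p$ group, then its fixed points surject onto the fixed points in any $t$-equivariant quotient. We refer to this as \textbf{coprime lifting}. Call $t\in\GL_2(\Z_p)$ \textbf{regular} if it is non-scalar and has finite order prime to $p$. Its centralizer is then $\Z_p[t]^\times$, whose Sylow pro-$p$ subgroup is $1+p\Z_p[t]$. For odd $p$ this last group is isomorphic to $\Z_p^2$, and its Frattini quotient is its image modulo $p^2$. Coprime lifting gives the following.

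\begin{lem}\label{Cartan}
Let $p$ be odd, and let $Q\subseteq1+pM_2(\Z_p)$ be a closed subgroup normalized by a regular element $t$. If $Q$ contains $1+p\Z_p[t]$ modulo $p^2$, then $Q$ contains $1+p\Z_p[t]$.
\end{lem}

\subsection{Inertia}\label{inertia}
Let $k/\Q_p$ be a finite extension with ramification index $e$, and let $E/k$ be semistable. For $\ell\ne p$, inertia acts unipotently on $T_\ell E$, and wild inertia acts trivially. If $\lambda$ is the character of a rational subgroup of order $p$, then on inertia
\[
\lambda=\theta^r,\qquad\overline\chi=\theta^e,\qquad 0\le r\le e,
\]
where $\theta$ is the fundamental character of level one, which maps onto $\F_p^\times$. See \cite[\S1]{Serre72} and \cite[\S3.4]{Raynaud}.

\begin{thm}[Fontaine {\cite[Thm. A]{Fontaine}}]\label{Font}
Let $k$ be a complete discretely valued field of characteristic $0$, with perfect residue field of characteristic $p$ and absolute ramification index $e$. For $u>ep/(p-1)-1$, the upper ramification group $\Gal_k^u$ acts trivially on the points of any finite flat commutative group scheme over $\mathcal O_k$ killed by $p$.
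\end{thm}

\subsection{The curve $X_0(p)$}\label{X0}
Let $p\ge5$, let $J$ be the Jacobian of $X_0(p)$, and let $w$ be the Atkin--Lehner involution. We write $h(P)$ for the absolute logarithmic Weil height of $j(P)$, with $h(P)=0$ at a cusp. Under an isogeny of degree $m$ this height changes by at most $10+12\log m$ \cite{Pazuki}.

We identify a point $P$ with the class of $P-\infty$ in $J(\overline\Q)\otimes\R$. Both cusps become zero, since their difference is torsion. The N\'eron--Tate pairing $\pr{\ }{\ }$ is positive definite and invariant under $w$ and $\Gal_\Q$.

Let $S_m$ send $(E,C)$ to the sum of the points $(E/H,(C+H)/H)$, where $H$ is cyclic of order $m$ and $H\cap C=0$. The Hecke operator $T_m$ is the sum of the $S_{m/k^2}$ with $k^2\mid m$ and $p\nmid k$. If $P$ is non-cuspidal and non-CM, the points occurring in $S_1P,S_2P,\dots$ are all distinct. For $1\le u\le p$, define
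\[
A(u)=\sum_{m\ge1}\frac{e^{-2\pi m/u}}{m}T_m,\qquad
B(u)=u^{-1/2}\sum_{m\ge1}e^{-2\pi m/u}T_m=\sum_{m\ge1}b_u(m)S_m .
\]
These series converge in the real Hecke algebra, and $A'(u)=2\pi u^{-3/2}B(u)$. Here $b_u(m)=u^{-1/2}\sum_{p\nmid k}e^{-2\pi mk^2/u}$. Comparison with an integral gives
\begin{equation}\label{b}
m^{-1/2}e^{-2\pi m/u}\ll b_u(m)\le(8m)^{-1/2},\qquad b_u(m)=(8m)^{-1/2}+O(u^{-1/2}).
\end{equation}
A newform $f$ with $w$-eigenvalue $\epsilon$ satisfies $f(i/u)=-\epsilon(u^2/p)f(iu/p)$. Hence on $J(\overline\Q)\otimes\R$ we have
\begin{equation}\label{FE}
B(u)=-\frac{u}{\sqrt p}\,wB(p/u).
\end{equation}
If $\epsilon=-1$, then $A(\sqrt p)$ has eigenvalue $L(f,1)/2$ on $f$. Kolyvagin and Logachev \cite{KL} proved that the quotient of $J$ attached to $f$ has finitely many rational points when $L(f,1)\ne0$. It follows that
\begin{equation}\label{KL}
A(\sqrt p)D=0\quad\text{for all }D\in J(\Q)\otimes\R\text{ with }wD=-D.
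\end{equation}

\section{Points of Large Height on $X_0(p)$}
We prove Theorem \ref{AL} in two stages. In \S3.1 we show that distinct points of $X_0(p)$ make an angle that is almost obtuse. In \S3.2 we compare this with the relations \eqref{FE} and \eqref{KL}. The consequence for isogeny characters is recorded in \S3.3.

\subsection{Estimates for the height pairing}
Let $\Sigma$ be the set of cusps and elliptic points of $X_0(p)$. It has at most six elements.

\begin{prop}\label{heights}
The following hold with absolute implied constants.
\begin{enumerate}
\item If $P\ne Q$, then $\pr PQ\le (h(P)+h(Q))/(p+1)+O(\log p)$.
\item If $j(P)\ne0,1728,\infty$, then $\pr PP\ge h(P)/6+\sum_{y\in\Sigma}\pr Py-O(h(P)/p+\log p)$.
\end{enumerate}
\end{prop}

\begin{proof}
For a place $v$ of $\Q$, let $(p+1)\mu_v$ be the pullback under $j$ of the uniform probability measure on the unit circle if $v=\infty$, and of the Gauss point otherwise. Let $g_v$ be the Green function on $X_0(p)(\C_v)$ for $\mu_v$, with mean zero and with singularity $-\log|t-t'|_v$ on the diagonal. Comparing Laplacians and means gives
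\begin{equation}\label{pull}
g_v(P,j^*a)=\log^+|j(P)|_v+\log^+|a|_v-\log|j(P)-a|_v .
\end{equation}
We write $\sum'_v$ for the sum over $v$ of the average over all embeddings into $\C_v$. For divisors of degree zero with disjoint supports, $\pr D{D'}=-\sum'_vg_v(D,D')$; see \cite{Zhang}. Apply this to $P-j^*a/(p+1)$ and $Q-j^*b/(p+1)$, where $a$ and $b$ are suitable roots of unity. The fibers of $j$ have class zero, so for $P\ne Q$ we obtain
\begin{equation}\label{pair}
\pr PQ=\frac{h(P)+h(Q)}{p+1}-{\sum_v}'g_v(P,Q).
\end{equation}
For $P$ as in (ii), put $r_v(P)=\lim_{Q\to P}\big(g_v(P,Q)+\log|j(P)-j(Q)|_v\big)$. Summing \eqref{pair} over the other $p$ points of the fiber through $P$, and using \eqref{pull}, we find
\[
\pr PP=\frac{2h(P)}{p+1}-{\sum_v}'r_v(P).
\]
By these formulas and the product formula, it is enough to prove
\begin{equation}\label{loc}
g_v(P,Q)\ge-c_v,\qquad r_v(P)\le\Lambda_v(P)+\sum_{y\in\Sigma}g_v(P,y)+c_v,
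\end{equation}
where $c_v=O(\log p)$ for $v\in\{p,\infty\}$, $c_v=0$ otherwise, and
\[
\Lambda_v=\tfrac23\log|j|_v+\tfrac12\log|j-1728|_v-\tfrac16\log^+|j|_v.
\]

First suppose $v$ is finite. The Deligne--Rapoport model $\mathcal X$ \cite{DR} is finite over $\PP^1_\Z$ and smooth away from $p$. Its fiber at $p$ consists of two lines crossing at the supersingular points, with thickness at most $3$. After a finite base extension and minimal desingularization, $g_v=i_v+\gamma_v$. Here $i_v\ge0$ is the normalized intersection number and $\gamma_v$ is the Green function of the reduction graph. We have $\gamma_v=0$ for $v\ne p$, and $\gamma_p=O(\log p)$ because the graph has diameter $O(\log p)$. This gives the first inequality of \eqref{loc}.

Let $\omega$ be the dualizing sheaf of $\mathcal X$. It pulls back to the dualizing sheaf of the desingularization, so $r_v(P)=\log\|dj\|_v(P)+\gamma_v(P,P)$ for the model norm on $\omega$. Regard $(dj)^6/(j^4(j-1728)^3)$ as a rational section of $\omega^6\otimes j^*\mathcal O(-\infty)$. On the generic fiber its poles lie in $\Sigma$ and have order at most $6$. It has no vertical poles, since $j$ is finite. The closure of $\Sigma$ lies in the smooth locus, because the elliptic points are ordinary at $p$. Thus $\log\|dj\|_v(P)\le\Lambda_v(P)+\sum_yi_v(P,y)$, and the second inequality follows.

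Now suppose $v=\infty$. Fix finitely many discs $\{|z|<1\}$ in $\PP^1(\C)$, independent of $p$, such that the smaller discs $\{|z|<1/2\}$ cover $\PP^1(\C)$. We arrange that each of $0,1728,\infty$ is the center of one disc and lies in the closure of no other. We take $z=j/2$ for the disc at $0$. Call a component of the preimage of a disc a \emph{chart}. It has a coordinate $t$ with $t^e=z$ for some $e\in\{1,2,3,p\}$. On its \emph{inner part}, where $|z|<1/2$, we have $|t|\le1-1/(2p)$.

Call a probability measure on a chart \emph{spread} if it is supported in $|t|\le1-1/(4p)$ and has logarithmic energy $O(\log p)$ in the coordinate $t$. By Dirichlet's principle, the energy on $X_0(p)(\C)$ of a signed measure of mass zero in a chart is at most its energy for the Neumann kernel $-\log|t-s|-\log|1-t\bar s|$ of that chart. So the difference of two spread measures on the same chart has energy $O(\log p)$.

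Call two charts adjacent if their inner parts meet. Adjacent charts share a spread measure, obtained by lifting a fixed small circle in the overlap of the two smaller discs. The graph of charts is connected, and each chart is within $O(1)$ steps of one of the two cuspidal charts. Thus this graph has diameter $O(1)$. Moreover, $\mu_\infty$ is a convex combination of spread measures. By the triangle and Cauchy--Schwarz inequalities for energy,
\[
\iint g_\infty\,d\nu\,d\nu'=\iint g_\infty\,d(\nu-\mu_\infty)\,d(\nu'-\mu_\infty)=O(\log p)
\]
for all spread $\nu,\nu'$.

Apply this to the circles of radius $1/(4p)$ about points $P$ and $Q$ in inner parts of charts. On each chart $\mu_\infty$ has a potential of size $O(1)$. After subtracting it, $g_\infty$ is superharmonic in each variable, so $g_\infty(P,Q)\ge-O(\log p)$. If $P$ and $Q$ lie in the inner part of one chart, adding $\log|t(P)-t(Q)|$ makes the function harmonic in each variable. The mean value property then gives
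\[
g_\infty(P,Q)=-\log|t(P)-t(Q)|+O(\log p).
\]
Hence $r_\infty(P)=\log|dj/dt|(P)+O(\log p)$. From $t^e=z$ we see that $\log|dj/dt|\le\Lambda_\infty+O(1)$ unless the chart is centered at some $y\in\Sigma$. In that case
\[
\log|dj/dt|(P)\le\Lambda_\infty(P)-\log|t(P)|+O(\log p)=\Lambda_\infty(P)+g_\infty(P,y)+O(\log p).
\]
This proves \eqref{loc}.
\end{proof}

\subsection{Proof of Theorem \ref{AL}}
Let $\Omega$ be the Galois orbit of $P$. We may assume $\#\Omega=n$. Suppose that $\Omega$ and $w\Omega$ are disjoint. Let $x$ be the sum of the points of $\Omega$, and set
\[
D=x-wx,\qquad h=h(P),\qquad\Theta=\pr PP,\qquad\eta=h/p+\log p .
\]
The symbol $o(\cdot)$ refers to $p\to\infty$ with $n$ fixed. Since $h\ge p^{9/10}$, we have $p^{5/6}\eta=o(h)$.

Let $R$ be any non-cuspidal, non-CM point with $h(R)\le2h$. Let $Q$ be a point of $\Omega\cup w\Omega$ or an elliptic point, and put $\Theta_Q=\Theta$ or $\Theta_Q=0$ accordingly. By Proposition \ref{heights}(i) and the bound for heights under isogeny,
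\begin{equation}\label{pos}
\sum_mb_u(m)\sum_{R'\in S_mR,\ R'\ne Q}\max(0,\pr{R'}Q)\ll u^{3/2}\eta\qquad(1\le u\le p).
\end{equation}
The term $R'=Q$ occurs at most once, with coefficient less than $1$, and it does not occur if $Q$ is elliptic. So $\pr{B(u)R}Q\le\Theta_Q+O(u^{3/2}\eta)$. Applying this with $p/u$ and $wQ$, we deduce from \eqref{FE} that
\begin{equation}\label{low}
\pr{B(u)R}Q\ge-\frac u{\sqrt p}\Theta_Q-o(h)\qquad(p^{1/3}\le u\le p^{1/2}).
\end{equation}
In this range of $u$, the left side of \eqref{pos} is also $o(h)$.

\emph{Step 1: $\Theta\ge h/7$ for large $p$.} Take $u=p^{1/3}$, $R=P$, and $Q=y$ elliptic. By \eqref{pos} we may discard the terms with $m>1$ from \eqref{low}. This leaves $\pr Py\ge-o(h)$, and Proposition \ref{heights}(ii) gives the claim.

\emph{Step 2: a lower bound for $\pr DD$.} For $R,R'\in\Omega$, put $k(R,R')=m^{-1/2}$ if $R'\in S_mR$ with $p\nmid m$, and $k(R,R')=0$ if there is no such $m$. We claim that the least eigenvalue of the symmetric matrix $k$ is at least $\beta=(1-2^{-1/2})^{n^2}$.

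Since $P$ is non-CM, points of $\Omega$ related in this way correspond to distinct vertices in the product of the Bruhat--Tits trees for the primes $\ell\ne p$. Keep each edge of the tree for $\ell$ independently with probability $\ell^{-1/2}$. Call two related points equivalent if they remain connected in every tree. Then $k$ is the expected value of the matrix of this random equivalence relation. Such a matrix is positive semidefinite. It is the identity as soon as one chosen edge between each related pair is removed, which happens with probability at least $\beta$. This proves the claim.

Let $\Gamma$ be the Gram matrix of $\Omega$. Its entries are at most $\Theta$ in absolute value. Take $u=p^{1/3}$ and $R,Q\in\Omega$ in \eqref{low}, and use \eqref{pos} to discard the terms with $R'\notin\Omega$. By \eqref{b}, every entry of $k\Gamma$ is at least $-o(\Theta)$. By Galois invariance, all columns of $k$ have the same sum $\kappa\le n$. Adding the entries of $k\Gamma$ gives
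\[
\kappa\pr xx\ge\tr(k\Gamma)-o(\Theta)\ge\beta n\Theta-o(\Theta).
\]
Since $\Omega$ and $w\Omega$ are disjoint, $\pr x{wx}\le o(\Theta)$ by Proposition \ref{heights}(i). Thus for large $p$,
\begin{equation}\label{DD}
\pr DD=2\pr xx-2\pr x{wx}\ge\beta\Theta.
\end{equation}

\emph{Step 3: an upper bound for $\pr DD$.} Let $Q\in\Omega\cup w\Omega$. Since $|a|=2\max(0,a)-a$, the estimates \eqref{pos} and \eqref{low} show that for large $p$,
\begin{equation}\label{abs}
\sum_mb_u(m)\,|\pr{S_mR}Q|\le4\Theta\qquad(p^{1/3}\le u\le p^{1/2}).
\end{equation}
Integrating $A'(u)=2\pi u^{-3/2}B(u)$, we find in the same range
\begin{equation}\label{diff}
\pr{(A(\sqrt p)-A(u))R}Q\ll u^{-1/2}\Theta.
\end{equation}

Fix $Z\ge2$, and call an integer \emph{rough} if it has no prime factor $\ell\le Z$. Define finitely many Hecke operators $M_\delta$ by $\sum_\delta M_\delta\delta^{-s}=\prod_{\ell\le Z}(1-T_\ell\ell^{-s}+\ell^{1-2s})$. By the Euler product,
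\[
\sum_\delta\delta^{-1}M_\delta A(\sqrt p/\delta)=\sum_{m\text{ rough}}\frac{e^{-2\pi m/\sqrt p}}mT_m=\sum_{m\text{ rough}}a(m)S_m,
\]
where $a(1)\ge1/2$ and $0\le a(m)\le2m^{-1}e^{-2\pi m/\sqrt p}$. Apply this identity to $D$ and pair with $Q$. By \eqref{KL}, $A(\sqrt p)M_\delta D=0$. Each $M_\delta D$ is a signed sum of $O_Z(n)$ non-CM points of height at most $2h$. So the left side contributes $O_Z(np^{-1/4}\Theta)$, by \eqref{diff}. On the right, every rough $m>1$ exceeds $Z$, so $a(m)\ll Z^{-1/2}b_{\sqrt p}(m)$ by \eqref{b}. Now \eqref{abs} gives $|\pr DQ|\le O(nZ^{-1/2})\Theta+o(\Theta)$. Summing over $Q$, we get
\[
\pr DD\le O(n^2Z^{-1/2})\Theta+o(\Theta).
\]
This contradicts \eqref{DD} if $Z$ is large in terms of $n$ and $p$ is large in terms of $n$ and $Z$. \qed

\subsection{Isogeny characters}
\begin{cor}\label{char}
For each $n$ there is a constant $p_2(n)$ with the following property. Let $E$ be a semistable non-CM elliptic curve over a number field $F$ of degree at most $n$. Let $\lambda$ be the character of a rational subgroup $C$ of prime order $p>p_2(n)$. Suppose $\lambda^e=\overline\chi^{\,r}$ on every inertia group above $p$, where $0\le r\le e\le n$. Then $e=2r$.
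\end{cor}
\begin{proof}
Suppose $e\ne2r$. If $j(E)$ is integral, we argue as in \cite{BD}. The character $\lambda^e\overline\chi^{-r}$ is unramified at all finite places, so it is trivial on the ideal $(2)=\prod\mathfr l^{e_{\mathfrak l}}$. Each $\lambda(\mathrm{Frob}_{\mathfrak l})$ is congruent to an eigenvalue $\pi_{\mathfrak l}$ of Frobenius. Hence a prime above $p$ divides $\prod\pi_{\mathfrak l}^{ee_{\mathfrak l}}-2^{r[F:\Q]}$. The product has absolute value $2^{e[F:\Q]/2}$ in every complex embedding. So the difference is a nonzero algebraic integer whose degree and conjugates are bounded in terms of $n$. This bounds $p$.

Otherwise $E$ has a place $v$ of multiplicative reduction, at which $v(j(E/C))=p^{\pm1}v(j(E))$. So one of the points $P=(E,C)$ and $wP$ has height at least $(p\log2)/n$. For large $p$, Theorem \ref{AL} gives $\sigma\in\Gal_\Q$ with $(E,C)^\sigma\cong(E/C,E[p]/C)$. The isomorphism is defined over a field $F'\supseteq F\sigma(F)$ of degree at most $2n^2$. On inertia groups of $F'$ above $p$, we therefore have $(\overline\chi/\lambda)^e=\overline\chi^{\,r}$ as well as $\lambda^e=\overline\chi^{\,r}$. Thus $\overline\chi^{\,e-2r}$ is trivial on these groups, and $p-1\le2n^3$.
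\end{proof}

\section{Inertia at a Large Prime}
Here we determine enough of the local image to find the scalars congruent to $1$ modulo $p$. We normalize the valuation by $v(p)=1$.

\begin{prop}\label{local}
Let $k/\Q_p$ be a finite extension with ramification index $e$, where $p>2e+2$, and let $E/k$ be semistable. Write the image of inertia on $T_pE$ as $W\rtimes\langle t\rangle$, where $W$ is the image of wild inertia.
\begin{enumerate}
\item If the reduction is ordinary or multiplicative, then $t$ is regular and $1+p\Pi\in W$. Here $\Pi\in\Z_p[t]$ is the idempotent whose image is the line on which inertia acts by $\chi$.
\item If the reduction is supersingular, then $W$ contains the scalars $1+p\Z_p$. Moreover, either $t$ is regular and $W\supseteq1+p\Z_p[t]$, or else some $g\in W$ satisfies $v(\det(g-1))=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $e<p$, we have $\det W=1+p\Z_p$. In case (i), inertia acts by matrices $\left(\begin{smallmatrix}\chi&*\\0&1\end{smallmatrix}\right)$, and $t$ is regular because $e<p-1$. By coprime lifting, some element of $W$ with determinant $1+p$ commutes with $t$. This element is $1+p\Pi$.

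In case (ii), let $r$ be the valuation of the coefficient of $T^p$ in the series $[p](T)$ of the formal group. Then $r\ge1/e$. We read off the valuations of torsion points from Newton polygons, as in \cite[\S1.10]{Serre72}.

First suppose $r\ge1$. Points of order $p$ have valuation $1/(p^2-1)$, and points of order $p^2$ have valuation $1/(p^2(p^2-1))$. So $L=k(E[p])$ is tamely ramified and $W\subseteq1+pM_2(\Z_p)$. Also $t$ has order at least $(p^2-1)/e>p-1$, so it is regular. Let $e_L$ be the absolute ramification index of $L$, and view $V=\Gal(k(E[p^2])/L)$ as an additive subgroup of $M_2(\F_p)$.

If $y$ has order $p^2$, then $L(y)/L$ is Galois and totally ramified of degree $p^2$. In the normalized valuation of $L(y)$, the point $y$ has valuation $e_L/(p^2-1)$, which is prime to $p$. For $\sigma\ne1$, the valuation of $\sigma y/y-1$ is $e_L$. So the unique ramification break of $L(y)/L$ is $e_L$, and the upper ramification group $V^{e_L}$ surjects onto $\Gal(L(y)/L)$. As the fields $L(y)$ generate $k(E[p^2])$, we also have $V^u=0$ for $u>e_L$. By local class field theory, $V^{e_L}$ is a $\Gal(L/k)$-equivariant quotient of $(1+p\mathcal O_L)/(1+p\mathfrak m_L)$. Inertia acts trivially on this group, so $t$ centralizes $V^{e_L}$. Since $\#V^{e_L}\ge p^2$, we get $V^{e_L}=\F_p[\bar t\,]$. Lemma \ref{Cartan} now gives $W\supseteq1+p\Z_p[t]$.

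Next suppose $r<1$, so that $E$ has a canonical subgroup. Choose a basis of $T_pE$ in which $t$ is diagonal and the first vector reduces to a generator $x$ of this subgroup. The other points of order $p$ have valuation $r/(p(p-1))$. Thus $W$ acts nontrivially on $E[p]$, and the homomorphism $g\mapsto g_{12}\bmod p$ is nonzero on $W$. If $py=x$, then $y$ has valuation $(1-r)/(p^2(p-1))$, so its $W$-orbit is all of $y+E[p]$. Hence the homomorphism $g\mapsto g_{21}/p\bmod p$ is nonzero as well. Choose $g\in W$ outside both kernels. Then $v(\det(g-1))=1$.

It remains to show that the scalar $p$ lies in the Lie algebra $\mathfrak w=\log W$ of Lemma \ref{Lie}. Suppose that $t^2$ is not scalar. Then $\mathfrak w$ is the direct sum of its diagonal, upper and lower parts, which are the eigenspaces of $t$. Decomposing $\log g$ shows that $\mathfrak w$ contains the matrices $E_{12}$ and $pE_{21}$, where $E_{ij}$ denotes a matrix unit. So it contains their bracket $\diag(p,-p)$. It also contains an element of $pM_2(\Z_p)$ which is diagonal with trace $p$. Thus $p\in\mathfrak w$.

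Finally, suppose that $t^2$ is scalar. Let $k'$ be the completed maximal unramified extension of a ramified quadratic extension of $k$. It has ramification index $e'=2e<p-1$, and $\Gal_{k'}$ acts through $W\times\langle t^2\rangle$. The ring $R=\Z_p[W]$ is therefore a $\Gal_{k'}$-submodule of $M_2(\Z_p)\cong(T_pE)^2$. So $R/pR$ is a subquotient of $E[p^m]^2$ for large $m$. Taking scheme-theoretic closures, we see that it comes from a finite flat group scheme killed by $p$. Since $e'>e'p/(p-1)-1$, Theorem \ref{Font} shows that $\Gal_{k'}^{e'}$ acts trivially on $R/pR$. As $k'$ is tamely ramified, this group equals $\Gal_{\Q_p}^1$, which $\chi$ maps onto $1+p\Z_p$. We obtain
\[
g'\in W\cap(1+pR)\quad\text{with}\quad\det g'=1+p .
\]
For $Y\in\mathfrak w$ we have $Y^2\equiv 0\pmod p$, and Cayley--Hamilton gives $\exp Y\in\Z_p+\Z_pY$. So $R\subseteq\Z_p+\mathfrak w$, and $\log g'=pa+pY$ with $a\in\Z_p$ and $Y\in\mathfrak w$. Since $\tr Y\in p\Z_p$ and $\tr\log g'=\log(1+p)$, the element $a$ is a unit. As $pa=\log g'-pY\in\mathfrak w$, we are done.
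\end{proof}

\section{The Non-CM Case}
We now prove Theorem \ref{Main} for non-CM curves, together with Theorem \ref{Ram}. Part (i) is obtained in \S5.2, and part (ii) follows in \S5.3 after a study of the entanglement of torsion fields.

Throughout, $E$ is a non-CM elliptic curve over a field $K$ of degree $d$. It is semistable over $F=K(E[12])$, which has degree at most $n=4608d$. Let $G=\rho_E(\Gal_F)$, and let $G_p$ be its $p$-adic projection. Define
\[
N_p=\{g\in G_p: G\text{ contains the element equal to $g$ at $p$ and to $1$ elsewhere}\}.
\]
Then $\prod_pN_p\subseteq G$. The group $N_p$ is normal in $\rho_{E,p^\infty}(\Gal_K)$, and by \S\ref{inertia} it contains the image of every wild inertia group above $p$. Fix $p_0\ge\max(2n+2,p_2(n))$. We call a prime \textbf{large} if it exceeds $p_0$, and \textbf{small} otherwise.

\subsection{Consequences of Goursat's Lemma}
\begin{lem}\label{Goursat}
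\leavevmode
\begin{enumerate}
\item If $p$ is odd, then $N_p$ contains the commutators of any pro-$p$ subgroup of $G_p$.
\item There is an $M\ge1$, depending only on $d$ and $p_0$, such that $g^M\in N_p$ for all small $p$ and all $g\in\GL_2(\Z_p)$.
\item If $p$ is large, then either $N_p\supseteq\SL_2(\Z_p)$ or $G_p$ has a normal Sylow pro-$p$ subgroup $O_p$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\ell\ne p$, a pro-$p$ subgroup of $\GL_2(\Z_\ell)$ embeds in $\GL_2(\F_\ell)$, so it has an abelian subgroup of index at most $2$. Any pro-$p$ subgroup of $G_p$ lies in the image of a Sylow pro-$p$ subgroup of $G$. Hence $[x^2,y^2]\in N_p$ for any two of its elements $x,y$. This gives (i).

Apply the same observation to the subgroup in Theorem \ref{CT}. For each $p$, we find that $N_p$ contains an open subgroup of $\SL_2(\Z_p)$ depending only on $p$ and $n$. Wild inertia shows that $\det N_p$ has index at most $pn$ in $\Z_p^\times$. So the index of $N_p$ in $\GL_2(\Z_p)$ is bounded in terms of $p$ and $n$, proving (ii).

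If the Sylow pro-$p$ subgroup of $G_p$ is not normal, then $\overline G_p\supseteq\SL_2(\F_p)$. By Goursat's Lemma, $G_p/N_p$ is a quotient of a closed subgroup of $\prod_{\ell\ne p}\GL_2(\Z_\ell)$. For $p\ge7$ it therefore has no composition factor $\mathrm{PSL}_2(\F_p)$. So $\overline N_p\supseteq\SL_2(\F_p)$, and Serre's lifting lemma \cite[IV.3.4]{Serre68} gives $N_p\supseteq\SL_2(\Z_p)$.
\end{proof}

\subsection{Homotheties at a large prime}
\begin{prop}\label{prop}
If $p$ is large, then $N_p$ contains the scalars $1+p\Z_p$, and one of the following holds.
\begin{enumerate}
\item There is a regular $t\in G_p$ with $N_p\supseteq1+p\Z_p[t]$.
\item Some $g$ in a pro-$p$ subgroup of $N_p$ satisfies $v(\det(g-1))=1$.
\end{enumerate}
\end{prop}
\begin{proof}
If some place above $p$ is supersingular, this follows from Proposition \ref{local}(ii). Otherwise, choose an idempotent as in Proposition \ref{local}(i) for each place above $p$, and consider all of their $G_p$-conjugates.

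Suppose that, modulo $p$, any two of these idempotents have the same image or the same kernel. Then they all have the same image, or they all have the same kernel, and this line is stable under $G_p$. On every inertia group above $p$, its character is $\overline\chi$ in the first case and trivial in the second. Both contradict Corollary \ref{char}.

So there are two such idempotents $\Pi$ and $\Pi'$ with different images and different kernels modulo $p$. Let $t\in G_p$ be regular with $\Pi\in\Z_p[t]$. In a basis where $\Pi=\diag(1,0)$, the entry $\Pi'_{22}$ is a unit. The space $\{Y\bmod p:1+pY\in N_p\}$ contains $\Pi$ and $\Pi'$. Averaging over conjugation by $t$ shows that it contains the diagonal part of $\Pi'$, and hence all diagonal matrices. Lemma \ref{Cartan} gives (i).
\end{proof}

Let $H_p$ be the closed normal subgroup of $G_p$ generated by $N_p$ and the images of all inertia groups above $p$. Let $\mu_{p-1}\subset\Z_p^\times$ be the group of roots of unity, and put $c_0=60\,(n^2)!$.

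\begin{prop}\label{tame}
If $p$ is large, then $H_p$ contains the scalars $\mu_{p-1}^{c_0}$.
\end{prop}
\begin{proof}
If $g$ reduces to a scalar, then $g^{p^m}$ tends to the corresponding root of unity. So we may work modulo $p$. Note that $\det\overline H_p$ contains all $n!$th powers. This is enough if $N_p\supseteq\SL_2(\Z_p)$, so assume the Sylow subgroup is normal.

If $\overline G_p$ is irreducible, its order is then prime to $p$. We claim that the scalar $(\det g)^{60}$ lies in $\overline H_p$ for each $g\in\overline H_p$. If the projective image is $A_4$, $S_4$ or $A_5$, this scalar is $g^{120}$. Otherwise $\overline G_p$ normalizes a Cartan subgroup, which contains $g^2$. In the non-split case, $(\det g)^2=g^{2(p+1)}$. In the split case, $(\det g)^2=g^2sg^2s^{-1}$ for any $s\in\overline G_p$ outside the Cartan subgroup.

Suppose $\overline G_p$ is reducible, with characters $\lambda$ and $\lambda'$. If $\lambda(g)=\lambda'(g)=a$, then $g^p=a$. By \S\ref{inertia}, inertia at a place $v\mid p$ has image $\{(a^{r_v},a^{e_v-r_v}):a\in\F_p^\times\}$ under $(\lambda,\lambda')$. If two places give $\Delta=r_ve_{v'}-r_{v'}e_v\ne0$, we obtain $(a^\Delta,a^\Delta)$ for all $a$, and $|\Delta|\le n^2$. If not, the ratios $r_v/e_v$ are all equal. By Corollary \ref{char} their common value is $1/2$, and we obtain $(a^{r_v},a^{r_v})$.
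\end{proof}

Lemma \ref{Goursat}(ii) and Propositions \ref{prop} and \ref{tame} prove Theorem \ref{Main}(i) for non-CM curves, with $c=c_0M$.

\subsection{Entanglement}
At a multiplicative place above $p$, inertia can act nontrivially on $T_qE$ for another prime $q$. The next lemma lets us remove this contribution. Write $U_q$ for the closed subgroup generated by the unipotent elements of $G_q$. In this subsection we enlarge $p_0$ so that $p_0\ge q_K$.

\begin{lem}\label{unip}
Let $q$ be a large prime for which $G_q$ has a normal Sylow pro-$q$ subgroup $O_q$. Let $a\in U_q$, and suppose $[g,a]\in N_q$ for all $g\in\rho_{E,q^\infty}(\Gal_K)$. Then $a\in N_q$.
\end{lem}
\begin{proof}
We have $U_q\subseteq O_q$. The group $\mathcal A=O_q/(O_q\cap N_q)$ is abelian by Lemma \ref{Goursat}(i), and the class of $a$ in $\mathcal A$ is fixed by $\Gal_K$. In case (i) of Proposition \ref{prop}, coprime lifting shows that $t$ fixes no nontrivial element of $\mathcal A$, and we are done.

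So assume we are in case (ii), with $g$ as given there. Since $q>q_K$, the character $\overline\chi$ takes a non-square value on $\Gal_K$. Hence $\rho_{E,q^\infty}(\Gal_K)$ contains a regular element $t$. It normalizes $O_q$, so it preserves the unique line fixed by $\overline O_q$. Choose a basis in which $t$ is diagonal and the first vector reduces into this line. Let $\alpha\ne1$ be the ratio of the eigenvalues of $t$.

Let $Q$ be the closed subgroup generated by $O_q\cap N_q$ and the commutators $[t,y]$ with $y\in O_q$. Its image in $\mathcal A$ is $(t-1)\mathcal A$, which has no nontrivial element fixed by $t$. It therefore suffices to show that $Q$ contains every unipotent $u\in G_q$. Write
\[
Y=\log u=\begin{pmatrix}y_0&y_1\\y_2&-y_0\end{pmatrix},\qquad y_0^2=-y_1y_2 .
\]

The Lie algebra $\mathfrak n=\log(O_q\cap N_q)$ is stable under conjugation by $t$ and by $u$, and so under bracket with $Y$. It contains $X=\log g$. Since $v(\det X)=1$, we have $v(X_{12})=0$ and $v(X_{21})=1$. Averaging over $t$, we see that $\mathfrak n$ contains the diagonal part of $[X,Y]$, which is
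\[
(X_{12}y_2-X_{21}y_1)\diag(1,-1).
\]
If $y_0\ne0$, the valuations of $X_{12}y_2$ and $X_{21}y_1$ have sum $2v(y_0)+1$. So they are distinct, and the smaller is at most $v(y_0)$. In every case, then, $\diag(y_0,-y_0)\in\mathfrak n\subseteq\log Q$.

It follows that $Y'=y_1E_{12}+y_2E_{21}$ lies in $\log O_q$. If $\alpha=-1$, then $Y'$ is an eigenvector for $t$. Otherwise both of its terms lie in $\log O_q$ and are eigenvectors. In either case the eigenvalues $\alpha^{\pm1}$ are not $1$ modulo $q$. If $y$ is the exponential of one of these eigenvectors, then $[t,y]=y^{\alpha^{\pm1}-1}$, so $y\in Q$. By Lemma \ref{Lie}, $\log Q$ is closed under addition. Thus $Y\in\log Q$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(ii) for non-CM curves]
We show that $N_p\supseteq(\Z_p^\times)^{c_0M}$ for all $p$, where $M$ now depends on $d$ and $q_K$. By Lemma \ref{Goursat}(ii) and Proposition \ref{prop}, it is enough to prove that $z^M\in N_p$ when $p$ is large and $z\in\mu_{p-1}^{c_0}$ has order a power of a prime $q\mid p-1$.

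By Proposition \ref{tame} and \S\ref{inertia}, some element of $G$ has component $z$ at $p$ and a component in $U_\ell$ at each $\ell\ne p$. Take its $M$th power. Multiplying by an element of $\prod_{\ell\ne p}N_\ell$, we make the component trivial at every small $\ell$, and at every $\ell\ne p$ with $N_\ell\supseteq\SL_2(\Z_\ell)$. By Lemma \ref{Goursat}(iii), each remaining component away from $p$ lies in the pro-$\ell$ group $O_\ell$. Let $\gamma\in G$ be the pro-$q$ part of the resulting element. Then $\gamma$ equals $z^M$ at $p$, some $a\in U_q$ at $q$, and $1$ elsewhere. Moreover, $a=1$ unless $q$ is as in Lemma \ref{unip}.

For $g\in\rho_E(\Gal_K)$, the commutator $[g,\gamma]$ lies in $G$ and is trivial away from $q$. So Lemma \ref{unip} gives $a\in N_q$. Hence $z^M\in N_p$.
\end{proof}

\subsection{Proof of Theorem \ref{Ram}}
We return to a choice of $p_0$ depending only on $d$. Since $[F:K]$ is bounded, it suffices to treat $F(P)$. At a supersingular place above $p$, the point $P$ lies in the formal group and has positive valuation at most $1/\varphi(p^k)$. So we may assume there is no such place. Let $e_0$ be the largest size of an orbit of $P$ under an inertia group above $p$.

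Fix such an inertia group $I$. The points $(\sigma-1)P$ with $\sigma\in I$ lie in a cyclic group on which $I$ acts by $\chi$. Choose $R=(\sigma-1)P$ of maximal order $p^m$. Choose $\tau\in I$ such that $\chi(\tau)$ has order at least $\varphi(p^m)/(2n)$ modulo $p^m$. The points $(\tau-1)\sigma P$ and $(\tau-1)P$ differ by $(\chi(\tau)-1)R$. So for some $P'\in\{P,\sigma P\}$, the point $(\chi(\tau)-1)R$ is a multiple of $(\tau-1)P'$. If $\tau^i$ fixes $P'$, then $1+\chi(\tau)+\dots+\chi(\tau)^{i-1}$ kills $(\tau-1)P'$, and hence $\chi(\tau)^i\equiv1\pmod{p^m}$. It follows that $\varphi(p^m)\le2ne_0$.

Now take the largest such $m$ over all $I$. Then $p^mP$ lies in the subgroup $T\subseteq E[p^\infty]$ fixed by every inertia group above $p$. This subgroup is stable under $\Gal_F$. By the Weil pairing, it does not contain $E[p^i]$ once $\varphi(p^i)>n$. If $p$ is large, Corollary \ref{char} gives $T=0$. If $p$ is small, Theorem \ref{CT} bounds the exponent of $T$ in terms of $d$. Thus $p^{k-m}$ is bounded in terms of $d$, and $\varphi(p^k)\le p^{k-m}\varphi(p^m)\ll_d e_0$. \qed

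\section{The CM Case}
It remains to prove Theorem \ref{Main} when $E$ has complex multiplication by an order $\mathcal O$ in an imaginary quadratic field $L$. Here the result follows from work of Bourdon and Clark \cite[Cor. 1.5]{BC}. They show that $\rho_E(\Gal_{KL})$ has index at most $\#\mathcal O^\times\cdot[KL:L(j(E))]\le6d$ in $(\mathcal O\otimes\widehat\Z)^\times$. The latter group is abelian and contains $\widehat\Z^\times$, so $\im\rho_E$ contains the $(6d)!$th power of every homothety. This completes the proof of Theorem \ref{Main}.

\end{document}
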